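\documentclass[a4paper,11pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[T1]{fontenc}
\usepackage[margin=2.8cm]{geometry}

\newcommand{\R}{\mathbb{R}}
\newcommand{\p}{\partial}
\newcommand{\eps}{\varepsilon}
\newcommand{\La}{\Lambda}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\ulin}{u_{\mathrm{lin}}}
\DeclareMathOperator{\dv}{div}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defi}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\title[Large data well-posedness of 2D wave equations]{Large data well-posedness of 2D wave equations with critical and supercritical nonlinearities}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

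\begin{abstract}
We prove that the equation $\p_t^2u-\Delta u+u(e^{4\pi u^2}-1)=0$ on a bounded domain of $\R^2$ is globally well-posed in the energy space, for data of any size. The domain is Lipschitz for the Dirichlet condition and $C^2$ for the Neumann condition. Then we show that on the plane, on flat tori and on rectangles, the growth of the nonlinearity need not be restricted either. The defocusing equation $\p_t^2u-\Delta u+F'(u)=0$ is globally well-posed in $H^s\times H^{s-1}$, for every $s>1$, whenever the even potential $F$ is log-convex at infinity. This covers $\exp(|u|^q)$ for all $q>2$ and all iterated exponentials. The proof combines a multiplier estimate with a maximum principle on a single light cone.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}
Consider the defocusing wave equation
\begin{equation}\label{eq}
\begin{gathered}
(\p_t^2-\Delta)u+f(u)=0\quad\text{in }\R_t\times\Omega_x,\\
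u(0,\cdot)=u_0,\qquad \p_tu(0,\cdot)=u_1,
\end{gathered}
\end{equation}
with the Dirichlet or the Neumann condition if $\Omega$ has a boundary. The unknown is real-valued. Throughout the paper $f$ is smooth and odd, and $\xi f(\xi)\geq0$ for all $\xi\in\R$. With $F(\xi)=\int_0^\xi f$, the conserved energy is
\[
E=\int_\Omega e(u)\,dx,\qquad e(u)=\tfrac12(\p_tu)^2+\tfrac12|\nabla u|^2+F(u).
\]

In dimension $d\geq3$, the theory for $f(u)=|u|^{p-1}u$ is divided by the exponent $p_c=1+\frac4{d-2}$. For $p=p_c$, global well-posedness in $\R^d$ goes back to Grillakis \cite{G} and Shatah--Struwe \cite{ShSt}. Bounded domains of $\R^3$ were treated by Burq--Lebeau--Planchon \cite{BLP} and Burq--Planchon \cite{BP}. Tao \cite{Tao} went a logarithm beyond the critical power for radial solutions in $\R^3$. For $p>p_c$, smooth solutions can blow up in high dimensions, as shown by Shao--Wei--Zhang \cite{SWZ1,SWZ2} and Cadiot--Ionescu--Palasek \cite{CIP}.

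In dimension two, the Sobolev embedding is replaced by the Moser--Trudinger inequality \cite{M,T}. We only need the following form of it, in which $U_\omega$ is the mean of $U$ on $\omega$.

\begin{prop}\label{MT}
Let $\omega\subset\R^2$ be a bounded Lipschitz domain. There are constants $c,C>0$, unchanged by dilations of $\omega$, such that $\|\nabla U\|_{L^2(\omega)}\leq A$ implies
\[
\int_\omega\exp\big(c\,A^{-2}(U-U_\omega)^2\big)\,dx\leq C|\omega|.
\]
\end{prop}

The critical growth is therefore $e^{\beta u^2}$. In $\R^2$, Nakamura--Ozawa \cite{NO} solved such equations for small data. Ibrahim--Majdoub--Masmoudi \cite{IMM1} reached the energy threshold given by the sharp Moser--Trudinger constant. In \cite{IMM2} they proved local well-posedness for all data in the energy space. They also showed there that the problem is ill-posed in $H^1\times L^2$ when $\xi^{-2}\log F(\xi)$ increases to infinity. Struwe proved that, for $f(u)=ue^{u^2}$, smooth data of any size give global smooth solutions in $\R^2$, first in the radial case \cite{St1} and then in general \cite{St2}. Scattering was studied in \cite{Sa,SaSt}.

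For a smooth bounded domain and
\begin{equation}\label{model}
f(u)=u(e^{4\pi u^2}-1),
\end{equation}
Ibrahim--Jrad \cite{IJ} obtained global well-posedness when $E_0:=2E\leq1$, and an instability result for $E_0>1$. To our knowledge, two questions have remained open: global existence for large energies in a bounded domain, and global regularity for a growth such as $\exp(|u|^q)$ with $q>2$, even in $\R^2$. We answer the first, and we answer the second on the plane, on flat tori and on rectangles. Our assumption on the nonlinearity is the following:
\begin{equation}\label{H}
\text{there is $\xi_0>0$ such that $f>0$ and $\log F$ is convex on $[\xi_0,\infty)$.}\tag{H}
\end{equation}
It holds for \eqref{model}, for $f(\xi)=\xi e^{\beta\xi^2}$, for $F(\xi)=\exp((1+\xi^2)^{q/2})-e$ with $q>1$, for $F(\xi)=\exp(\exp\xi^2)-e$, and so on. It puts no upper bound on the growth of $F$.

Let $V=H^1_0(\Omega)$ in the Dirichlet case and $V=H^1(\Omega)$ in the Neumann case. Let $\cD$ be the domain of the corresponding Laplacian in $L^2(\Omega)$. Our first result removes the energy restriction of \cite{IJ}.

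\begin{thm}\label{A}
Let $\Omega\subset\R^2$ be a bounded domain, Lipschitz in the Dirichlet case and $C^2$ in the Neumann case. Assume \eqref{H} and
\begin{equation}\label{crit}
|f'(\xi)|\leq Ce^{\beta\xi^2}\quad\text{for some }C,\beta>0.
\end{equation}
Then, for every $(u_0,u_1)\in V\times L^2(\Omega)$, problem \eqref{eq} has a unique solution
\[
u\in C(\R,V)\cap C^1(\R,L^2(\Omega)).
\]
The energy is conserved and $f(u)\in C(\R,L^2(\Omega))$. For each $T>0$, the map $(u_0,u_1)\mapsto(u,\p_tu)$ is locally Lipschitz from $V\times L^2$ to $C([-T,T],V\times L^2)$. If $(u_0,u_1)\in\cD\times V$, then $(u,\p_tu)\in C(\R,\cD\times V)$.
\end{thm}

Two ideas in the proof are due to Struwe \cite{St2}. One is to apply the dilation multiplier after subtracting a typical value of $u$ on the mantle of the light cone. The other is that the Moser--Trudinger inequality improves when the angular derivative is small. As in \cite{BLP}, the Dirichlet boundary term is controlled by the $L^2$ norm of the normal derivative. We obtain a quantitative multiplier estimate at each fixed time (Proposition \ref{cone}), valid for finite energy solutions and up to a rough boundary. No Strichartz estimate is needed.

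Our second result removes the growth condition \eqref{crit}. On a rectangle, $H^s$ stands for the domain of $(1-\Delta)^{s/2}$ with the chosen boundary condition.

\begin{thm}\label{B}
Let $\Omega$ be $\R^2$, a flat two-dimensional torus, or a rectangle with the Dirichlet or the Neumann condition. Assume \eqref{H} and let $s>1$. Then, for every $(u_0,u_1)\in H^s\times H^{s-1}$, problem \eqref{eq} has a unique solution
\[
u\in C(\R,H^s)\cap C^1(\R,H^{s-1}),
\]
and it depends continuously on the data. In particular, data lying in every $H^s$ give global smooth solutions.
\end{thm}

By the ill-posedness result of \cite{IMM2} quoted above, the range $s>1$ is optimal.

The proof rests on the transport equation for the transversal derivative along a light cone, in the integrated form \eqref{mean}. At a maximum point of $u$, this identity shows that a nonnegative force $f(u)$ cannot create a sharp peak. On the other hand, a wide peak carries too much potential energy. It remains to exclude changes of sign of $u$ near the peak. For this we choose a long range of scales on which the energy flux is small, and we use a barrier to locate a peak at those scales.

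\begin{rem}
(1) In Theorem \ref{A}, ``locally Lipschitz'' means Lipschitz near each point. This is compatible with the instability result of \cite{IJ}, which rules out uniform continuity on bounded sets when $E_0>1$.

(2) For the Dirichlet problem in a smooth domain, the solutions of Theorem \ref{A} belong to $L^8_{loc}(\R,C^{1/8}(\Omega))$. This follows from $f(u)\in C(\R,L^2)$ and the Strichartz estimate of \cite{IJ}.

(3) Assumption \eqref{H} is used only through the conclusions of Lemma \ref{nonlin}, and Theorem \ref{A} only needs the first of them.

(4) We do not prove Theorem \ref{B} for domains with curved boundary. Its proof uses the fundamental solution in $\R^2$, and we do not control the refocusing of waves by a curved boundary.
\end{rem}

Section 2 fixes the notation, and Section 3 contains two elementary lemmas. Section 4 gives the local theory. The multiplier estimate is proved in Section 5, and both theorems are proved in Section 6.

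\section{Notation}
We write $u_t=\p_tu$, $\p_\theta=x_1\p_2-x_2\p_1$, $a_+=\max(a,0)$, and
\[
G=1+F,\qquad \cL=\tfrac12u_t^2-\tfrac12|\nabla u|^2-F(u).
\]
The functions $F$ and $G$ are even, and nondecreasing on $[0,\infty)$. The open disc of center $x$ and radius $r$ is $B(x,r)$, and $B_r=B(0,r)$. The letters $c$ and $C$ denote positive constants which may change from line to line.

When we study a solution near a point of space-time, we move this point to the origin and reverse time. Thus our light cones open towards $t>0$. Their sections are $D_t=B_t\cap\Omega$, and we set
\[
\cE(t)=\int_{D_t}e(u)(t,x)\,dx,\qquad
P(t)=\int_{D_t}\Big(e(u)+u_t\,\frac xt\cdot\nabla u\Big)(t,x)\,dx.
\]
Completing the square gives
\begin{equation}\label{P}
2P(t)=\int_{D_t}\Big[\Big(u_t+\frac xt\cdot\nabla u\Big)^2+\Big(1-\frac{|x|^2}{t^2}\Big)|\nabla u|^2+\frac{|\p_\theta u|^2}{t^2}+2F(u)\Big]dx.
\end{equation}
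In particular $0\leq P\leq2\cE$.

\section{Preliminary estimates}

\begin{defi}\label{adm}
A number $\overline M>0$ is an \emph{admissible level} if
\[
|f(\xi)|\leq\exp\big((\log G(\overline M))^{1/10}\big)\,G(\xi)\qquad\text{for all }|\xi|\leq\overline M.
\]
\end{defi}

\begin{lem}\label{nonlin}
Assume \eqref{H}. Then
\begin{equation}\label{struct}
6F(\xi)-(\xi-m)f(\xi)\leq C\,G(m)\qquad\text{for all }\xi,m\in\R.
\end{equation}
Moreover, $G$ is unbounded and there are arbitrarily large admissible levels.
\end{lem}

\begin{proof}
The function $\varphi(\xi)=\log F(\max(|\xi|,\xi_0))$ is convex on $\R$ and grows at least linearly. So $G$ grows at least exponentially. If $|\xi|\leq\xi_0$, the left side of \eqref{struct} is at most $C(1+|m|)\leq CG(m)$. If $|\xi|>\xi_0$, put $a=\varphi(\xi)-\varphi(m)$. By convexity, $(\xi-m)f(\xi)=F(\xi)\varphi'(\xi)(\xi-m)\geq aF(\xi)$. Hence the left side of \eqref{struct} is at most
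\[
e^{\varphi(m)}e^a(6-a)\leq e^5e^{\varphi(m)}\leq CG(m).
\]

The inequality $\varphi'>\varphi^2$ cannot hold on a half-line $[\xi_1,\infty)$, since $1/\varphi$ would become negative. So $\varphi'(\overline M)\leq\varphi(\overline M)^2$ for arbitrarily large $\overline M$. As $\varphi'=f/F$ is nondecreasing on $(\xi_0,\infty)$, we then have $|f|/G\leq C+(\log G(\overline M))^2$ on $[-\overline M,\overline M]$. Such an $\overline M$ is admissible once it is large.
\end{proof}

The next lemma is a local variant of Struwe's improved Moser--Trudinger inequality \cite{St2}.

\begin{lem}\label{aniso}
Let $A\geq1$, $0<\eps\leq1$, and let $U\in H^1(B_1)$ satisfy
\[
\|\nabla U\|_{L^2(B_1)}\leq A,\qquad \|\nabla U\|_{L^2(B_{1/4})}+\|\p_\theta U\|_{L^2(B_1)}\leq\eps.
\]
Let $\omega=B(y_0,d)\cap B_1$, where $|y_0|\leq1$ and $0<d\leq2$. Then
\begin{equation}\label{an}
\int_\omega\exp\Big(\frac c\eps\big(|U-U_\omega|-C\big)_+^2\Big)\,dy\leq C|\omega|,
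\end{equation}
with $c$ and $C$ depending only on $A$.
\end{lem}

\begin{proof}
We first prove \eqref{an} with a square $Q$ in place of $\omega$, assuming that $\|\p_1U\|_{L^2(Q)}\leq A$ and $\|\p_2U\|_{L^2(Q)}\leq\eps$. By dilation, $Q=(0,1)^2$. Let $n=\lceil1/\eps\rceil$ and $R_k=(\frac{k-1}n,\frac kn)\times(0,1)$ for $1\leq k\leq n$. When $R_k$ is stretched to a unit square, the Dirichlet integral of $U$ becomes at most $A^2/n+n\eps^2\leq(A^2+2)\eps$. By Proposition \ref{MT},
\[
\int_{R_k}\exp\big(c\,\eps^{-1}(U-U_{R_k})^2\big)\leq C|R_k|.
\]
The function $y_1\mapsto\int_0^1U(y_1,y_2)\,dy_2$ has total variation at most $A$, so $|U_{R_k}-U_Q|\leq A$. Summing over $k$ gives the estimate on $Q$.

Now let $h=d/100$. Cover $\omega\cap B_{1/8}$ by a bounded number of squares of side $h$ contained in $B_{1/4}$. Cover the rest of $\omega$ by a bounded number of squares of side $h$ in the polar coordinates $(r,\theta)$, contained in $\{1/8\leq r\leq1\}$. We keep only the pieces which meet $\omega$. The first part applies to each piece, with $A$ and $\eps$ multiplied by an absolute constant. All the pieces, and $\omega$ itself, have area comparable to $d^2$ and lie in the closure of the convex set $B(y_0,2d)\cap B_1$. By the Poincar\'e inequality on that set, the means of $U$ on the pieces are within $CA$ of $U_\omega$. Adding the estimates proves \eqref{an}.
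\end{proof}

\section{The local existence}
We begin with the setting of Theorem \ref{A}. For the corresponding large data result in $\R^2$, see \cite{IMM2}.

\begin{lem}\label{nem}
Under \eqref{crit}, the map $u\mapsto f(u)$ is locally Lipschitz from $H^1(\Omega)$ to $L^2(\Omega)$.
\end{lem}

\begin{proof}
By Proposition \ref{MT}, there is $\eps_0>0$ such that $\int_\Omega e^{8\beta g^2}\leq C$ whenever $\|g\|_{H^1}\leq2\eps_0$. Given $u_*\in H^1$, choose a bounded function $a\in H^1$ with $\|u_*-a\|_{H^1}\leq\eps_0$. Since $u^2\leq2a^2+2(u-a)^2$, the function $e^{\beta u^2}$ is bounded in $L^4$ on the ball $\|u-u_*\|_{H^1}\leq\eps_0$. For $u$ and $\tilde u$ in this ball,
\[
\|f(u)-f(\tilde u)\|_{L^2}\leq C\|u-\tilde u\|_{L^4}\big\|e^{\beta u^2}+e^{\beta\tilde u^2}\big\|_{L^4}\leq C(u_*)\|u-\tilde u\|_{H^1}.\qedhere
\]
\end{proof}

In this setting, a \emph{solution} on an interval $I$ is a function $u\in C(I,V)\cap C^1(I,L^2)$ which satisfies the equation in $V'$. By Lemma \ref{nem}, $f(u)\in C(I,L^2)$, so this is equivalent to Duhamel's formula. We call $u$ \emph{regular} if $(u,u_t)\in C(I,\cD\times V)\cap C^1(I,V\times L^2)$.

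\begin{prop}\label{loc}
Under the assumptions of Theorem \ref{A}, each datum in $V\times L^2$ has a unique maximal solution, on an interval $[0,T^*)$. For $T<T^*$, all nearby data have solutions on $[0,T]$, with Lipschitz dependence on the data. Data in $\cD\times V$ give regular solutions. The energy is conserved. If $T^*<\infty$, then $\|f(u(t))\|_{L^2}$ is unbounded as $t\to T^*$.
\end{prop}

\begin{proof}
The linear equation defines a strongly continuous group on $V\times L^2$, whose generator has domain $\cD\times V$. Existence and uniqueness follow from Lemma \ref{nem} and the contraction principle. The orbit $u([0,T])$ is compact in $V$. So $f$ is uniformly Lipschitz on the balls of some fixed radius centered on this orbit, and Gronwall's lemma gives the dependence on the data.

For data in $\cD\times V$, Duhamel's formula gives $(u,u_t)(h)-(u_0,u_1)=O(h)$ in $V\times L^2$. By the Lipschitz dependence, $u$ is Lipschitz from $[0,T]$ to $V$. Thus $f(u)\in W^{1,\infty}((0,T),L^2)$, and the linear theory \cite[Chapter 4]{CH} shows that $u$ is regular. The functional $\int_\Omega F(u)$ is $C^1$ on $V$, with differential $f(u)$. Hence the energy is conserved for regular solutions, and by density for all solutions.

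Finally, suppose that $T^*<\infty$ and $f(u)$ is bounded in $L^2$. Then $(u,u_t)$ has a limit in $V\times L^2$ at $T^*$, by Duhamel's formula, and the solution can be continued.
\end{proof}

In the setting of Theorem \ref{B} the local theory is classical. Let $\Omega$ be the plane or a torus, and let $s>1$. Then $H^s\subset L^\infty$, the map $u\mapsto f(u)$ is Lipschitz on bounded subsets of $H^s$, and $\|f(u)\|_{H^s}\leq C(\|u\|_{L^\infty})\|u\|_{H^s}$. The contraction principle and Gronwall's lemma give the following statement.

\begin{prop}\label{locs}
Let $\Omega$ be the plane or a flat torus, and let $s>1$. Problem \eqref{eq} is locally well-posed in $H^s\times H^{s-1}$. Data of norm at most $A$ give solutions with $|u|\leq C(A)$ on a time interval of length $c(A)>0$. The solution can be continued, and keeps any additional Sobolev regularity of its data, as long as $\|u(t)\|_{L^\infty}$ stays bounded.
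\end{prop}

\section{Estimates in a light cone}

\subsection{The multiplier identities}
Let $u$ be a solution on $[t_1,t_2]$ in the setting of Theorem \ref{A}. Let $\chi(t,x)$ be a Lipschitz function and $m\in\R$. The multipliers $\chi u_t$ and $\chi(u-m)$ give
\begin{align}
\Big[\int_\Omega\chi\,e(u)\Big]_{t_1}^{t_2}&=\iint\big(\chi_t\,e(u)-u_t\nabla u\cdot\nabla\chi\big),\label{id1}\\
\Big[\int_\Omega\chi(u-m)u_t\Big]_{t_1}^{t_2}&=\iint(u-m)(\chi_tu_t-\nabla\chi\cdot\nabla u)\notag\\
&\qquad+\iint\chi\big(u_t^2-|\nabla u|^2-(u-m)f(u)\big).\label{id2}
\end{align}
The double integrals are over $(t_1,t_2)\times\Omega$, and \eqref{id2} requires $m\chi(t,\cdot)\in V$. Both identities hold for regular solutions, and extend to all solutions by Proposition \ref{loc}. Taking $\chi=\min(1,(t+r-|x|)_+/\kappa)$ in \eqref{id1} and letting $\kappa\to0$, we find that
\begin{equation}\label{mono}
t\longmapsto\int_{D_{t+r}}e(u)(t,x)\,dx\quad\text{is nondecreasing, for each }r\geq0.
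\end{equation}

For a Lipschitz vector field $X(t,x)$, we \emph{define} the boundary term $\cB(X;t_1,t_2)$ by
\begin{equation}\label{id3}
\Big[\int_\Omega u_t\,X\cdot\nabla u\Big]_{t_1}^{t_2}=\iint\Big(u_t\,\p_tX\cdot\nabla u-\sum_{i,k}\p_iX_k\,\p_iu\,\p_ku-\cL\dv X\Big)+\cB(X;t_1,t_2).
\end{equation}

\begin{lem}\label{bdry}
We have $\cB(X;t_1,t_2)=0$ if $X$ vanishes near $\p\Omega$, and also, in the Neumann case, if $X$ is tangent to $\p\Omega$. In the Dirichlet case there is a smooth vector field $Y(x)$, depending only on $\Omega$, such that for all $X$
\[
|\cB(X;t_1,t_2)|\leq\|X\|_{L^\infty}\,\cB(Y;t_1,t_2).
\]
\end{lem}

\begin{proof}
By density we may assume that $u$ is regular. In each of the cases considered, the integral of $\dv\big((\frac12u_t^2-F(u))X\big)$ over $\Omega$ vanishes. The equation then gives $\cB(X;t_1,t_2)=\int_{t_1}^{t_2}\cR(X(t),u(t))\,dt$, where
\[
\cR(X,g)=\int_\Omega\Big(\Delta g\;X\cdot\nabla g+\sum_{i,k}\p_iX_k\,\p_ig\,\p_kg-\frac12|\nabla g|^2\dv X\Big)dx.
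\]
For $g\in H^2_{loc}$, the integrand is the divergence of $(X\cdot\nabla g)\nabla g-\frac12|\nabla g|^2X$. This proves the first assertion, since $\cD\subset H^2_{loc}(\Omega)$, and $\cD\subset H^2(\Omega)$ when $\Omega$ is $C^2$ \cite[Chapter 2]{Gr}.

For the second assertion we use the standard approximation of a Lipschitz domain (\cite{Ne}, \cite[Theorem 1.12]{V}). There are smooth domains $\Omega_n\Subset\Omega$ exhausting $\Omega$, and a smooth field $Y$ on $\R^2$, such that $Y\cdot\nu\geq1$ on every $\p\Omega_n$. Here $\nu$ is the outer normal.

Let $g\in\cD$, and let $g_n$ be its projection on $H^1_0(\Omega_n)$ for the Dirichlet inner product. Then $g_n\to g$ in $H^1_0(\Omega)$, $\Delta g_n=\Delta g$ in $\Omega_n$, and $g_n\in H^2(\Omega_n)$. The divergence theorem in $\Omega_n$ gives
\[
\cR(X,g)=\lim_{n\to\infty}\frac12\int_{\p\Omega_n}(X\cdot\nu)\,|\p_\nu g_n|^2.
\]
Hence $|\cR(X,g)|\leq\|X\|_{L^\infty}\cR(Y,g)$, and we integrate in time.
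\end{proof}

\subsection{The main estimate}
Suppose that $0\in\overline\Omega$. We distinguish three cases. In each of them we fix a small $T_0\in(0,1]$ and a vector field $X_0$ on $B_{T_0}$.
\begin{itemize}
\item[(Int)] $0\in\Omega$. We require $\overline{B_{T_0}}\subset\Omega$ and take $X_0=x$.
\item[(Dir)] $0\in\p\Omega$, with the Dirichlet condition. We require $|B_T\setminus\Omega|\geq cT^2$ for $T\leq T_0$, and take $X_0=x$.
\item[(Neu)] $0\in\p\Omega$, with the Neumann condition. After a rotation, $\Omega=\{x_2>\gamma(x_1)\}$ near $0$, where $\gamma\in C^2$ and $\gamma(0)=\gamma'(0)=0$. For $T\leq T_0$, the sets $T^{-1}D_T$ are uniformly bi-Lipschitz equivalent to a half disc. We take
\[
X_0=\big(x_1,\;x_2-\gamma(x_1)+x_1\gamma'(x_1)\big),
\]
which is tangent to $\p\Omega$.
\end{itemize}
In all cases,
\begin{equation}\label{X0}
X_0=x+O(|x|^2),\qquad\nabla X_0=\mathrm{Id}+O(|x|).
\end{equation}

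\begin{prop}\label{cone}
In the setting of Theorem \ref{A}, let $u$ be a solution on $[0,T]$, with $T\leq T_0$ and $\cE(T)\leq A$. Let $\mu=\cB(Y;0,T)$ in case {\rm(Dir)}, and $\mu=0$ otherwise. Then, for $0<\delta\leq1/2$,
\begin{equation}\label{Pest}
P(T)\leq C\eta^{1/4},\qquad\text{where}\quad\eta=\cE(T)-\cE(\delta T)+\delta+T+\mu.
\end{equation}
The constant depends only on $A$, $f$ and the domain near $0$. The same estimate holds, with $T_0=1$ and $\mu=0$, for smooth solutions on $[0,T]\times\R^2$, assuming only \eqref{H}.
\end{prop}

\begin{proof}
We may assume that $\eta\leq1$. Smooth solutions in the plane are treated as in case (Int); for them all the identities below are classical.

\textbf{Step 1: The trace on the mantle.}
Let $v(y)=u(|y|,y)$ for $y\in D_T$. The solution extends slightly beyond $T$, and both sides of \eqref{Pest} are continuous under time translations of $u$. So it suffices to treat $u(\cdot+\tau)$ for almost every small $\tau>0$. By the theorems of Fubini and Lebesgue, we may therefore assume the following.
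\begin{itemize}
\item The point $\tau=0$ is a Lebesgue point of $\tau\mapsto(u,u_t,\nabla u)(\tau+|y|,y)$ in $L^2(D_T)$, and of $\tau\mapsto F(u(\tau+|y|,y))$ in $L^1(D_T)$.
\item We have $v\in H^1(D_T)$ and $\nabla v=\nabla u+u_t\,n$, where $n=y/|y|$. In case (Dir), the extension of $v$ by zero belongs to $H^1(B_T)$.
\end{itemize}
Let $\chi=\min(1,(t-|x|)_+/\kappa)$. As $\kappa\to0$, the terms of \eqref{id1}, \eqref{id2} and \eqref{id3} which contain derivatives of $\chi$ converge to integrals on the mantle. In particular, \eqref{id1} gives the flux identity
\begin{equation}\label{flux}
\cE(t)=\int_{D_t}j\,dy,\qquad j=\tfrac12|\nabla v|^2+F(v).
\end{equation}
Splitting $D_T$ into $D_{\delta T}$ and its complement, we deduce that
\begin{equation}\label{f1}
\int_{D_T}|y|\,j\,dy\leq CT\eta,\qquad\|\nabla v\|_{L^1(D_T)}\leq CT\eta^{1/2}.
\end{equation}

In case (Dir), let $m=0$. Otherwise, let $m$ be a median of $v$ on $D_T\setminus D_{T/2}$. In all cases $F(v)\geq F(m)$ on at least half of this set, so
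\begin{equation}\label{f2}
T^2G(m)\leq C\eta.
\end{equation}
Each of the sets $\{v\geq m\}$ and $\{v\leq m\}$ has area at least $cT^2$; in case (Dir) this refers to the extension of $v$ to $B_T$. The Sobolev--Poincar\'e inequality therefore gives
\begin{equation}\label{f3}
\|v-m\|_{L^2(D_T)}\leq C\|\nabla v\|_{L^1(D_T)}\leq CT\eta^{1/2}.
\end{equation}

\textbf{Step 2: The dilation multiplier.}
On $[0,t]$, we add \eqref{id1} with the weight $t\chi$, \eqref{id3} with $X=\chi X_0$, and one half of \eqref{id2}. Then we let $\kappa\to0$. By Lemma \ref{bdry}, the boundary term is at most $CT\mu$. The integrands on the mantle are $|y|j$, $\frac12(v-m)\,n\cdot\nabla v$, and
\[
(u_t+n\cdot\nabla u)\,X_0\cdot\nabla u+\cL\,X_0\cdot n=(n\cdot\nabla v)(X_0\cdot\nabla v)-j\,X_0\cdot n=O(|y|j).
\]
In the other terms, replacing $X_0$ by $x$ costs $O(T^2)$, by \eqref{X0}. The integrand inside the cone is then
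\[
e(u)-|\nabla u|^2-2\cL+\tfrac12\big(u_t^2-|\nabla u|^2-(u-m)f(u)\big)=3F(u)-\tfrac12(u-m)f(u),
\]
and this is at most $CG(m)$ by \eqref{struct}. Put $I(t)=\int_{D_t}(u-m)u_t\,dx$. Using \eqref{f1}, \eqref{f2} and \eqref{f3}, we obtain for $0<t\leq T$
\begin{equation}\label{dil}
\begin{split}
tP(t)+\tfrac12I(t)&\leq C\int_{D_T}\big(|y|j+|v-m||\nabla v|\big)\,dy+CT^3G(m)+CT(T+\mu)\\
&\leq CT\eta^{1/2}.
\end{split}
\end{equation}

\textbf{Step 3: Conclusion.}
Since $P\geq0$, \eqref{dil} gives $I(t)\leq CT\eta^{1/2}$ on $(0,T]$. Integrating $\p_t(u-m)^2$ over the cone, we find
\[
\int_{D_T}(u(T,x)-m)^2dx=\int_{D_T}(v-m)^2dy+2\int_0^TI(t)\,dt\leq CT^2\eta^{1/2}.
\]
By the Cauchy--Schwarz inequality, $|I(T)|\leq CT\eta^{1/4}$. Inserting this in \eqref{dil} at $t=T$ proves \eqref{Pest}.
\end{proof}

\section{The global existence}

\subsection{The critical growth: Proof of Theorem \ref{A}}
By Proposition \ref{loc} and the time symmetry, we only have to exclude $T^*<\infty$. Suppose that $T^*<\infty$ and replace $t$ by $T^*-t$. Then $u$ is a solution on $(0,T^*]$. It is bounded in $H^1(\Omega)$, because the energy controls $\nabla u$ and $u_t$. Let $p=2\beta+1$, so that $f(\xi)^2\leq Ce^{p\xi^2}$. We show that each $x^*\in\overline\Omega$ has a neighborhood $\mathcal O$ such that
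\begin{equation}\label{goal}
\limsup_{t\to0^+}\int_{\mathcal O\cap\Omega}e^{pu(t,x)^2}dx<\infty.
\end{equation}
Since $\overline\Omega$ is compact, $f(u)$ is then bounded in $L^2$, which contradicts Proposition \ref{loc}. We take $x^*=0$.

\textbf{Step 1: Inside the cone.}
By \eqref{mono}, $\cE(t)$ decreases to a limit $\cE_*$ as $t\to0$. In case (Dir), the quantity $\cB(Y;t_1,t_2)$ is nonnegative by Lemma \ref{bdry}. By \eqref{id3}, it is additive with respect to the interval and bounded. Hence $\mu(T):=\lim_{\tau\to0}\cB(Y;\tau,T)$ is finite and tends to $0$ with $T$. In the other cases, put $\mu(T)=0$.

We apply Proposition \ref{cone} to $u(\cdot+\tau)$ with $\delta=T$, and let $\tau\to0$. This gives
\begin{equation}\label{P0}
P(T)\leq C\big(\cE(T)-\cE_*+2T+\mu(T)\big)^{1/4}\longrightarrow0\qquad\text{as }T\to0.
\end{equation}

\textbf{Step 2: Outside the cone.}
Let $\eps>0$. Choose $t_0>0$, and then $r>0$, so small that $\int_{D_{t_0+2r}}e(u)(t_0)\leq\cE_*+\eps^2$. By \eqref{mono},
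\begin{equation}\label{ext}
\int_{D_{2r}\setminus D_t}e(u)(t,x)\,dx\leq\eps^2\qquad\text{for }0<t\leq t_0.
\end{equation}

\textbf{Step 3: Exponential integrability.}
Decreasing $r$ if necessary, we define a function $\tilde u$ on $B_r$ as follows. It is $u(t)$ in case (Int), and the extension of $u(t)$ by zero in case (Dir). In case (Neu) it is
\[
\tilde u(x)=u\big(t,x_1,|x_2|+\gamma(x_1)\big).
\]
On the upper half disc, this change of variables is $x+O(|x|^2)$, and its differential is $\mathrm{Id}+O(|x|)$. By \eqref{P}, \eqref{P0} and \eqref{ext}, for all sufficiently small $t$ we have $\|\tilde u\|_{H^1(B_r)}\leq C$ and
\begin{equation}\label{small}
\|\nabla\tilde u\|_{L^2(B_r\setminus B_{2t})}+\|\nabla\tilde u\|_{L^2(B_{t/2})}+t^{-1}\|\p_\theta\tilde u\|_{L^2(B_{2t})}\leq C\eps,
\end{equation}
with $C$ independent of $\eps$, $r$ and $t$.

Let $m$ be the mean of $\tilde u$ on $B_{3t}\setminus B_{2t}$. Set $g=\tilde u$ on $B_r\setminus B_{2t}$, $g=m$ on $B_t$, and
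\[
g(x)=m+\Big(\frac{|x|}t-1\Big)\Big(\tilde u\Big((4t-|x|)\frac x{|x|}\Big)-m\Big)\qquad\text{for }t\leq|x|\leq2t.
\]
The Poincar\'e inequality on the annulus and \eqref{small} give $\|\nabla g\|_{L^2(B_r)}\leq C\eps$. The mean of $g$ on $B_r$ is bounded uniformly in $t$, since $g=\tilde u$ on $B_r\setminus B_{r/2}$. If $\eps$ is small enough, Proposition \ref{MT} thus bounds $\int_{B_r}e^{4pg^2}$ uniformly in $t$.

The function $U(y)=(\tilde u-g)(2ty)$ belongs to $H^1_0(B_1)$, and $\|\nabla U\|_{L^2}\leq C$. So its mean is bounded. By \eqref{small}, it satisfies the assumptions of Lemma \ref{aniso} with $C\eps$ in place of $\eps$. Taking $\omega=B_1$, we get $\int_{B_1}e^{4pU^2}\leq C$ if $\eps$ is small enough.

We fix such an $\eps$. Since $\tilde u^2\leq2g^2+2(\tilde u-g)^2$, the Cauchy--Schwarz inequality bounds $\int_{B_r}e^{p\tilde u^2}$ uniformly for small $t$. This proves \eqref{goal}, and Theorem \ref{A}.\qed

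\subsection{The supercritical growth: Proof of Theorem \ref{B}}
The theorem is a consequence of the following a priori bound.

\begin{prop}\label{apriori}
Let $\Omega$ be the plane or a flat torus. Assume \eqref{H}, and let $s>1$ and $A>0$. There is $N_0=N_0(f,\Omega,s,A)$ with the following property. Let $\overline M$ be an admissible level with $\log G(\overline M)\geq N_0$. Let $u$ be a solution on $[0,T]$, $T\leq1$, such that $(u,u_t)$ is continuous with values in every $H^k\times H^{k-1}$ and $\|(u_0,u_1)\|_{H^s\times H^{s-1}}\leq A$. Then $|u|\leq\overline M$ on $[0,T]\times\Omega$.
\end{prop}

\begin{proof}[Proof of Theorem \ref{B}]
Let $\Omega$ be the plane or a torus, and suppose that the lifespan $T^*$ of a solution is finite. After a time translation, $T^*\leq1$. Let $A$ be strictly larger than the norm of the data. By Lemma \ref{nonlin}, there is an admissible level $\overline M$ with $\log G(\overline M)\geq N_0$. For $T<T^*$, Proposition \ref{locs} shows that $u$ is the limit in $C([0,T],H^s)$ of solutions to which Proposition \ref{apriori} applies. So $|u|\leq\overline M$ on $[0,T^*)\times\Omega$, and the solution can be continued. This is a contradiction.

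For a rectangle, we use sine series in the Dirichlet case and cosine series in the Neumann case. They identify $H^s$ with the functions in $H^s$ of the doubled torus which are odd, respectively even, in each variable. Since $f$ is odd, uniqueness shows that the flow on the torus preserves these symmetries. The result follows.
\end{proof}

\begin{proof}[Proof of Proposition \ref{apriori}]
Set
\[
N=\log G(\overline M),\qquad L=N^{1/10},\qquad\La=e^L,\qquad M=\overline M-3/\La.
\]
The constants below depend only on $f$, $\Omega$, $s$ and $A$, and $N$ is large in terms of them. Note that $M\to\infty$ as $N\to\infty$, and that each fixed power of $\La$ is $e^{o(N)}$. Since $\overline M$ is admissible,
\begin{equation}\label{Lam}
|f(\xi)|\leq\La G(\xi),\qquad G(\xi')\leq e^{\La|\xi-\xi'|}G(\xi)\qquad\text{for }|\xi|,|\xi'|\leq\overline M.
\end{equation}

Suppose that the conclusion fails. We replace $T$ by the first time at which $\|u(t)\|_{L^\infty}=M$. By Proposition \ref{locs}, $T\geq c$. In the case of a torus we lift $u$ to the plane. The supremum of $|u(T,\cdot)|$ is attained at some point $x_0$, and we replace $u(t,x)$ by $u(T-t,x_0+x)$. The data are now given at $t=T$, and
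\[
|u|\leq M\ \text{ on }[0,T]\times\R^2,\qquad|u(0,0)|=M.
\]
The energy of the data in any unit disc is bounded. So the flux identity \eqref{flux}, at an arbitrary vertex $(t,x)\in[0,T]\times\R^2$, gives
\begin{equation}\label{Gflux}
\int_{|y|\leq T-t}G\big(u(t+|y|,x+y)\big)\,dy\leq C.
\end{equation}

Let $\ulin$ be the free wave with the same data as $u$ at $t=T$. It is bounded in $C([0,T],H^s)\cap C^1([0,T],H^{s-1})$, and hence in $C^\alpha([0,T]\times\R^2)$ for $\alpha=\frac12\min(s-1,1)$. Put
\[
w=u-\ulin+\ulin(0,0).
\]
Then $(\p_t^2-\Delta)w=-f(u)$. At $t=T$, the function $w$ is constant and $w_t=0$. Writing $z=(t,x)$, we have
\begin{equation}\label{uw}
|u(z)-w(z)|\leq C\min(1,|z|^\alpha).
\end{equation}

\textbf{Step 1: A H\"older estimate.}
Let $z,z'\in[0,T]\times\R^2$ and $0<\sigma\leq1$. Suppose that $|f(u)|\leq\Gamma$ on the part $t\leq T$ of the solid forward light cones of height $\sigma$ with vertices $z$ and $z'$. We claim that
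\begin{equation}\label{hold}
|w(z)-w(z')|\leq C(\Gamma\sigma^2+\La)\Big(\frac{|z-z'|}\sigma\Big)^{1/2}.
\end{equation}
Let $W(\tau,y)=\frac1{2\pi}(\tau^2-|y|^2)^{-1/2}$ for $|y|<\tau$, and $W=0$ elsewhere. Then
\[
w(z)=\ulin(0,0)-\int_{[0,T]\times\R^2}W(\zeta-z)f(u(\zeta))\,d\zeta.
\]
Put $h=2|z-z'|$ and $a=\tau-|y|$. Let $W_h=W\min(1,h/a)$ for $a>0$, and $W_h=0$ otherwise. We have
\[
|W(\zeta-z)-W(\zeta-z')|\leq C\big(W_h(\zeta-z)+W_h(\zeta-z')\big).
\]
Indeed, the values of $\tau\pm|y|$ at the two points differ by at most $h$. If $a\geq2h$ at the first point, we use the mean value theorem. Otherwise $a<3h$ at both points, and we use the triangle inequality.

Next, $W_h\leq\tau^{-1/2}k(a)$, where $k(a)=a^{-1/2}\min(1,h/a)$ and $\int_0^\infty k=4\sqrt h$. The region $\tau\leq\sigma$ therefore contributes at most $C\Gamma\sigma^{3/2}\sqrt h$. In the region $\tau>\sigma$ we use the variables $(a,y)$, and integrate first in $y$. By \eqref{Lam} and \eqref{Gflux}, this region contributes at most $C\La\sigma^{-1/2}\sqrt h$. This proves \eqref{hold}.

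As a first application, take $\sigma=1$ and $\Gamma=\La e^N$. We get $|u(0,x)|\geq M-C$ for $|x|\leq e^{-3N}$. Since $\|u(0,\cdot)\|_{H^1(B_1)}\leq C$, Proposition \ref{MT} gives $M\leq C\sqrt N$. In particular,
\begin{equation}\label{Msmall}
\overline M\leq\La,\qquad|w|\leq\La.
\end{equation}

\textbf{Step 2: A range of scales with small flux.}
Consider the numbers $b=e^{-N/4}\La^{-26i}$, $i=0,1,\dots$, which are at least $e^{-N/3}$. There are at least $cL^9$ of them, and the intervals $(\La^{-26}b,b)$ are disjoint. The function $\cE$ is monotone and bounded. So we can fix
\[
b\in[e^{-N/3},e^{-N/4}]\qquad\text{such that}\qquad\cE(b)-\cE(\La^{-26}b)\leq CL^{-9}.
\]
Proposition \ref{cone}, with $\delta=1/\La$, gives
\begin{equation}\label{window}
P(t)\leq CL^{-9/4}\leq L^{-2}\qquad\text{for }\La^{-25}b\leq t\leq b.
\end{equation}
Let $K=\{(t,x):|x|\leq t\leq b\}$. By \eqref{uw},
\begin{equation}\label{uwK}
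|u-w|\leq1/\La\qquad\text{on }K.
\end{equation}

\textbf{Step 3: The barrier.}
We solve, backwards in time,
\[
\psi'=\La^{-7}G(\psi)^{1/2},\qquad\psi(b)=M+2/\La.
\]
For a fixed $\xi>0$, crossing the interval $[\xi,\xi+1]$ takes a time at least $\La^7G(\xi+1)^{-1/2}$, which exceeds $b$ for large $N$. So $\psi$ is positive and increasing on $[0,b]$, and
\begin{equation}\label{psilarge}
\psi(0)\longrightarrow\infty\qquad\text{as }N\to\infty.
\end{equation}
Also $\La\geq\psi(b)-\psi(t)\geq(b-t)\psi'(t)$, that is,
\begin{equation}\label{psi}
G(\psi(t))^{-1/2}\geq\La^{-8}(b-t).
\end{equation}
Thus $G(\psi(0))\leq\La^{16}e^{2N/3}<e^{N-3}\leq G(M)$, and so $|w(0,0)|=M>\psi(0)$. On the other hand, $|w|\leq M+1/\La<\psi(b)$ on $K$.

Hence there is a largest $t_1\in(0,b)$ such that $|w(t_1,x_1)|=\psi(t_1)$ for some $|x_1|\leq t_1$. Write $z_1=(t_1,x_1)$ and $M_1=\psi(t_1)$. Changing $u$ into $-u$ if necessary, we have
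\begin{equation}\label{touch}
w(z_1)=M_1\leq M+1/\La,\qquad|w(t,x)|\leq\psi(t)\quad\text{on }K\cap\{t\geq t_1\}.
\end{equation}
We introduce three lengths:
\[
\ell=G(M_1)^{-1/2},\qquad\sigma=\La^5\ell,\qquad\rho=\La^{-22}\sigma.
\]
As long as $\psi\leq M_1+1/\La$, \eqref{Lam} gives $\psi'\leq2\La^{-7}/\ell=2\La^{-2}/\sigma$. Since $\psi(b)\geq M_1+1/\La$, it follows that $t_1+2\sigma\leq b$ and
\begin{equation}\label{slope}
0\leq\psi(t_1+r)-M_1\leq2\La^{-2}r/\sigma\qquad\text{for }0\leq r\leq2\sigma.
\end{equation}
On $K\cap\{t_1\leq t\leq t_1+2\sigma\}$ we therefore have $|u|\leq M_1+2/\La$, and hence $|f(u)|\leq e^2\La\ell^{-2}=e^2\La^{11}\sigma^{-2}$. By \eqref{hold} and \eqref{uwK},
\begin{equation}\label{osc0}
|u(z)-u(z')|\leq C\qquad\text{if }z,z'\in K\cap\{t_1\leq t\leq t_1+\sigma\}\text{ and }|z-z'|\leq2\rho.
\end{equation}
Finally, \eqref{psi} gives $\rho\geq\La^{-25}(b-t_1)$, so that
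\begin{equation}\label{t2}
t_2:=t_1+\rho\geq\La^{-25}b.
\end{equation}
Thus \eqref{window} applies on $[t_2,t_1+\sigma]$.

\textbf{Step 4: The sign of $u$ near $z_1$.}
We show that
\begin{equation}\label{sign}
u(t_1+|y|,x_1+y)\geq M_1-C>0\qquad\text{for }|y|\leq\sigma.
\end{equation}
The last inequality comes from \eqref{psilarge}. For $|y|\leq\rho$, the first one follows from \eqref{osc0}.

For $t_2\leq t\leq t_1+\sigma$ and $|q|\leq1$, put $U(t,q)=u(t,tq)$. Then $\|\nabla U(t)\|_{L^2(B_1)}\leq C$. By \eqref{P} and \eqref{window},
\begin{equation}\label{Usmall}
\|t\p_tU(t)\|_{L^2(B_1)}+\|\nabla U(t)\|_{L^2(B_{1/4})}+\|\p_\theta U(t)\|_{L^2(B_1)}\leq C/L.
\end{equation}
Fix $y$ with $r:=|y|\in[\rho,\sigma]$, and set
\[
t_3=t_1+r,\qquad q_1=\frac{x_1}{t_1},\qquad q_3=\frac{x_1+y}{t_3},\qquad d=\frac{2r}{t_3}\leq2,\qquad\omega=B(q_1,d)\cap B_1.
\]
Both $q_1$ and $q_3$ belong to $\overline\omega$, since $t_3(q_3-q_1)=y-rq_1$. Let $m(t)$ be the mean of $U(t)$ on $\omega$.

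Take $t\in[t_2,t_3]$ and $q\in\overline\omega$. Let $\omega'$ be the image of $\omega$ under the homothety of center $q$ and ratio $\rho/(2\sigma)$. By convexity $\omega'\subset\omega$, and $|\omega'|=\frac14\La^{-44}|\omega|$. Since $td\leq2\sigma$, every $q'\in\omega'$ satisfies $t|q'-q|\leq2\rho$. So $|U(t,q')-U(t,q)|\leq C$ on $\omega'$, by \eqref{osc0}. Lemma \ref{aniso}, with $\eps=C/L$, now gives
\[
\La^{-44}\exp\Big(cL\big(|U(t,q)-m(t)|-C\big)_+^2\Big)\leq C.
\]
As $\La=e^L$, we conclude that
\begin{equation}\label{osc1}
|U(t,q)-m(t)|\leq C\qquad\text{for }t\in[t_2,t_3],\ q\in\overline\omega.
\end{equation}

Next, $|\omega|\geq cd^2$, so \eqref{Usmall} gives
\[
|m(t_3)-m(t_2)|\leq\frac C{Ld}\log\frac{t_3}{t_2}.
\]
If $d\leq1$, then $t_2\geq t_3(1-d/2)$ and the logarithm is at most $d$. If $d>1$, the logarithm is at most $25L$, by \eqref{t2}. In both cases $|m(t_3)-m(t_2)|\leq C$. With \eqref{osc1}, this gives $|U(t_3,q_3)-U(t_2,q_1)|\leq C$. By \eqref{osc0}, $|U(t_2,q_1)-u(z_1)|\leq C$. This proves \eqref{sign}.

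\textbf{Step 5: The maximum principle on the cone.}
Let $S(t,r)$ be the mean of $w(t,\cdot)$ on the circle of center $x_1$ and radius $r$. For $0\leq r\leq R:=T-t_1$, set
\[
\overline w(r)=S(t_1+r,r),\qquad J(r)=(\p_rS-\p_tS)(t_1+r,r),
\]
and let $\overline f(r)$ be the mean of $f(u(t_1+r,\cdot))$ on the same circle. At the points $(t_1+r,r)$ we have $2\p_rS=J+\overline w\,'$, and the equation gives
\[
J'=\p_r^2S-\p_t^2S=\overline f-\frac{\p_rS}r.
\]
Therefore
\[
(\sqrt r\,J)'=\sqrt r\;\overline f-\frac{\overline w\,'}{2\sqrt r}.
\]
Now $J(R)=0$, because of the data of $w$, and $\overline w(r)=M_1+O(r)$ as $r\to0$. We integrate from $0$ to $R$, and integrate the last term by parts. The result is
\begin{equation}\label{mean}
\frac14\int_0^R\frac{M_1-\overline w(r)}{r^{3/2}}\,dr+\frac{M_1-\overline w(R)}{2\sqrt R}+\int_0^R\sqrt r\;\overline f(r)\,dr=0.
\end{equation}

By \eqref{sign}, $\overline f\geq0$ on $[0,\sigma]$. By \eqref{Lam} and \eqref{Gflux},
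\[
\int_\sigma^R\sqrt r\,|\overline f|\,dr\leq\sigma^{-1/2}\int_0^R|\overline f|\,r\,dr\leq C\La\sigma^{-1/2}.
\]
By \eqref{Msmall} and $R\geq\sigma$, the middle term of \eqref{mean} and the part $r\geq\sigma$ of the first term are also $O(\La\sigma^{-1/2})$. Hence
\[
\int_0^\sigma\frac{M_1-\overline w(r)}{r^{3/2}}\,dr\leq C\La\sigma^{-1/2}.
\]
Put $\phi(y)=\psi(t_1+|y|)-w(t_1+|y|,x_1+y)$. By \eqref{touch}, $\phi\geq0$ on $B_\sigma$. The last inequality and \eqref{slope} give
\[
\int_{B_\sigma}\frac{\phi(y)}{|y|^{5/2}}\,dy\leq C\La\sigma^{-1/2}.
\]

Let $r_1=\La^{-4}\sigma=\La\ell$. The mean of $\phi$ on $B_{r_1}$ is at most $Cr_1^{1/2}\La\sigma^{-1/2}=C/\La$. By Chebyshev's inequality and \eqref{uwK},
\[
u(t_1+|y|,x_1+y)\geq M_1-C/\La
\]
on at least half of $B_{r_1}$. On that set $G(u)\geq cG(M_1)=c\,\ell^{-2}$, by \eqref{Lam}. The flux bound \eqref{Gflux} at the vertex $z_1$ now yields
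\[
C\geq c\,r_1^2\,\ell^{-2}=c\,\La^2.
\]
This is impossible for large $N$, and the proposition is proved.
\end{proof}

\end{document}
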